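\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\inn}{\textnormal{in}}
\newcommand{\out}{\textnormal{out}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}

\begin{document}

\title{Robust historic behaviour near a saddle-focus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An orbit has historic behaviour if its time averages do not converge. Takens asked whether this can happen persistently on a set of positive Lebesgue measure. Earlier answers produce dense subsets of open sets of systems, or open sets within classes that preserve invariant subspaces. We show that on every closed manifold of dimension at least three there is a $C^r$-open set of vector fields, $20\le r\le\infty$, \emph{each} of which has an open set of points with historic behaviour. In particular, the flows for which almost every point lies in the basin of a physical measure are not dense. The examples have a saddle-focus whose two unstable branches return closer and closer to its stable manifold. These returns are governed by a doubling operator. Using the helical shape of the passage near the saddle-focus, we prove that this operator has an attracting cycle.
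\end{abstract}

\maketitle

{\small\noindent\emph{MSC 2020:} 37C10, 37C20, 37C29, 37C40, 37E20}

\section{Introduction}\label{intro}

\subsection{The object of study}
Following Ruelle \cite{Ruelle}, an orbit is said to have \emph{historic behaviour} if the time averages of some continuous function along it have no limit. The classical example is Bowen's planar flow, in which an open set of orbits is attracted to a cycle of two saddles \cite{Gaunersdorfer, Takens94}. That cycle is broken by arbitrarily small perturbations. Takens \cite{Takens08} asked whether there are \emph{persistent} classes of smooth dynamical systems for which the points with historic behaviour form a set of positive Lebesgue measure. This is known as \emph{Takens' last problem}.

We study the strongest form of the question, in which persistent means open in the space of all vector fields. Palis' global conjecture \cite{Palis} predicts a negative answer. In its usual reading it asserts that, for a dense set of systems, almost every point belongs to the basin of one of finitely many physical measures.

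\subsection{The results}
Our main result is Theorem \ref{main-thm}. On any closed manifold of dimension at least three, and for $20\le r\le\infty$, it gives a non-empty open set of $C^r$ vector fields all of which have a wandering domain made of points with historic behaviour. No symmetry or invariant subspace is imposed on the perturbations. Corollary \ref{cor} draws two consequences. The statistical part of Palis' conjecture fails for flows, even if infinitely many physical measures are allowed. Moreover, historic behaviour on an open set occurs for an open set of polynomial vector fields of some fixed degree in $\RR^3$.

Our proof involves a mechanism similar to one used by Lohse and Rodrigues \cite[Sections 5 and 7]{LR} near singular cycles. An orbit that enters a neighbourhood of a rotating saddle at distance $z$ from the stable manifold turns by an angle proportional to $\ln z$. A segment is therefore mapped into a helix, and any prescribed angle is attained on a geometric sequence of strips. They use this to find horseshoes and multipulse connections near a cycle between an equilibrium and a periodic solution. For a saddle-focus the observation goes back to Shilnikov \cite{Shilnikov}.

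Here we use it to control a renormalization. The multipulse transition with $2^{n+1}$ pulses is obtained from the one with $2^n$ pulses by a doubling operator. By placing each return in a suitable strip, far down the sequence, we can reset the angle between one doubling and the next. This leaves enough freedom to cancel every unstable direction of the operator (Proposition \ref{prop-cycle}). Both unstable branches of the saddle-focus then go through infinitely many doublings, for all nearby vector fields and at the same rate (Proposition \ref{prop-tower}). An open set of orbits follows the two branches alternately, for geometrically increasing times.

\subsection{State of art}
Hofbauer and Keller \cite{HK} found quadratic maps for which almost every point has historic behaviour. Colli and Vargas \cite{CV} constructed wandering domains near a homoclinic tangency of a surface diffeomorphism. Kiriki and Soma \cite{KS} proved that diffeomorphisms with historic wandering domains are dense in every Newhouse open set of $C^r$ surface diffeomorphisms, $2\le r<\infty$. Berger and Biebler \cite{BB} treated the smooth, analytic and polynomial cases. Related results for flows and in higher dimension are due to Labouriau and Rodrigues \cite{LabRod}, Barrientos \cite{Barrientos}, and Kiriki, Nakano and Soma \cite{KNS}. Talebi \cite{Talebi} obtained a residual subset of the maximal bifurcation locus of rational maps.

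These works answer Takens' question with persistence understood as density or genericity in a suitable class. The examples are obtained by infinitely many adjustments, and are not shown to survive a further perturbation. Attracting heteroclinic cycles do give open sets of examples, but only among systems that preserve a family of invariant subspaces \cite{Gaunersdorfer}. To our knowledge, no open set was known without such a constraint.

The use of a doubling operator is due to Feigenbaum and to Coullet and Tresser. Collet, Eckmann and Lanford \cite{CEL} analysed it for singularities of exponent close to one, where the scaling factor is small, and we work in a similar regime. Homburg and Young \cite{HY} applied renormalization to cascades of homoclinic doublings. Martens and Winckler \cite{MW} found infinitely renormalizable Lorenz maps with no physical measure. In those settings infinite renormalizability has positive codimension. The new point here is that a complex exponent allows it to be an open property.

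\subsection{Framework of the paper}
Section \ref{setting} fixes the setting, and Section \ref{local} describes the local and transition maps. In Section \ref{doubling} we find an attracting cycle of the doubling operator. Section \ref{multipulses} shows that this cycle controls the multipulse transitions of the flow. The main theorem is stated and proved in Section \ref{center}, and Section \ref{conclusion} lists what remains open.

\section{The setting}\label{setting}
Let $M$ be a smooth closed manifold and let $\mathcal{X}^r(M)$ be the space of $C^r$ vector fields on $M$ with the $C^r$ topology. The flow of $X\in\mathcal X^r(M)$ is denoted by $\varphi_t$.

\begin{definition}
For a continuous function $\chi:M\to\RR$ and $p\in M$, let
$$\operatorname{osc}(\chi,p)=\limsup_{T\to\infty}\frac1T\int_0^T\chi(\varphi_t(p))\,dt-\liminf_{T\to\infty}\frac1T\int_0^T\chi(\varphi_t(p))\,dt .$$
The point $p$ has \emph{historic behaviour} if $\operatorname{osc}(\chi,p)>0$ for some $\chi$. A \emph{wandering domain} is a non-empty open set $U$ such that $\varphi_t(U)\cap U=\emptyset$ for all large $t$.
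\end{definition}

Until the last step of the proof of Theorem \ref{main-thm}, $M$ has dimension three. Everything takes place in one chart, with coordinates $(w,z)\in\CC\times\RR$. We write $B_a$ for the closed ball of radius $a$ centered at the origin $O$, and
$$L_s(w,z)=(-sw,\,z),\qquad s=\nu+i\omega .$$
The organizing center is a $C^\infty$ vector field $X_0$ with the following properties.
\begin{enumerate}
\item[\textbf{(H1)}] On $B_5$ we have $X_0=L_{s_0}$, where $s_0=\nu_0+i\omega_0$, $\nu_0>9/10$ is irrational, $\omega_0>0$ and $|s_0|<11/10$. Thus $O$ is a saddle-focus.
\item[\textbf{(H2)}] The two branches of $W^u(O)$ leave $B_5$ and come back to the cylinder $|w|=1$, $|z|<1$, inside two disjoint flow boxes $\mathcal T^+$ and $\mathcal T^-$. The sign is that of $z$ on the outgoing branch.
\end{enumerate}
The value of $s_0$ is chosen in Section \ref{doubling}. A last hypothesis \textbf{(H3)}, which prescribes the transitions along $\mathcal T^\pm$, is given in Section \ref{center}.

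\section{Local and Transition Maps}\label{local}

\subsection{Linearization near $O$}
We need Sternberg's theorem \cite{Sternberg} with control of the dependence on the vector field. We recall the standard argument.

\begin{lemma}\label{lem-lin}
Every $X$ that is $C^{20}$-close to $L_{s_0}$ on $B_5$ is taken to a linear vector field $\gamma L_s$ by a $C^2$ change of coordinates $H$ defined on $B_3$. As $X\to L_{s_0}$ in $C^{20}$, we have $H\to\mathrm{id}$ in $C^2$, $\gamma\to1$ and $s\to s_0$.
\end{lemma}

\begin{proof}
Since $\nu_0$ is irrational, the eigenvalues $1,-s_0,-\bar s_0$ are non-resonant. So an affine and a polynomial change of coordinates, both close to the identity, bring $X$ to the form $L+N$, with $L=\gamma L_s$ and $N(p)=O(|p|^{13})$. The invariant manifolds of $O$ are then graphs $z=\alpha(w)$ and $w=\beta(z)$ of $C^{18}$-small functions that vanish to order $13$ at the origin. Replace $(w,z)$ by $(w-\beta(z),z-\alpha(w))$. Now $w=0$ and $z=0$ are invariant, $N$ is still $O(|p|^{13})$, and its $C^{15}$ norm $\varepsilon$ on $B_4$ is small.

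By Taylor's formula, $N$ is a sum of monomials of degree $13$ with $C^2$-small coefficients. Each monomial has degree at least $7$ in $z$ or in $(\re w,\im w)$. Multiply $N$ by a fixed bump function, supported in $B_4$ and equal to $1$ on $B_{7/2}$. We obtain $N=N_1+N_2$ on $\RR^3$, with
$$|D^lN_1|\le C\varepsilon|z|^5,\qquad |D^lN_2|\le C\varepsilon|w|^5,\qquad l=0,1,2 .$$
Let $\psi_t$ be the flow of $L+N$. By the invariance of $w=0$ and $z=0$, for $t\ge0$ its orbits satisfy $|w(t)|\le e^{-4t/5}|w(0)|$ and $|z(-t)|\le e^{-4t/5}|z(0)|$. Also, $\|e^{tL}\|$ and $\|D\psi_t\|$ are at most $e^{6|t|/5}$, and $\|D^2\psi_t\|\le Ce^{12|t|/5}$. Set
$$H_0=\mathrm{id}+\int_0^\infty e^{-tL}N_2\circ\psi_t\,dt-\int_0^\infty e^{tL}N_1\circ\psi_{-t}\,dt .$$
The integrands are $O(\varepsilon e^{(18/5-4)t})$ in $C^2(B_{7/2})$, so $H_0$ is $C^2$-close to the identity. Integration by parts gives $DH_0\cdot(L+N)=LH_0$. We take for $H$ the composition of $H_0$ with the preliminary changes.
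\end{proof}

\subsection{Local map near $O$}
From now on $X$ is $C^{20}$-close to $X_0$ and $(w,z)$ are its linearizing coordinates. Consider the cross sections
$$\Sigma^{\inn}=\{w=e^{i\theta},\ |z|<1\},\qquad \Sigma^{\out(\pm)}=\{|w|<1,\ z=\pm1\}.$$
A point $(\theta,z)\in\Sigma^\inn$ with $z=\pm h$ and $h>0$ reaches $\Sigma^{\out(\pm)}$ after time $\gamma^{-1}\ln(1/h)$, at the point
\begin{equation}\label{Pi}
\Pi(\theta,h)=e^{i\theta}h^s=h^\nu e^{i(\theta+\omega\ln h)} .
\end{equation}
A vertical segment is thus wound infinitely many times around $W^u(O)$. This is the counterpart for a saddle-focus of the helix in \cite{LR}.

\subsection{Transition maps}
Following $\mathcal T^\pm$, we get a $C^2$ map from a disc around $w=0$ in $\Sigma^{\out(\pm)}$ to $\Sigma^\inn$. We write it as $\Psi^\pm(w)=(\theta,h)$, where $h=\pm z$ is the \emph{height}. With this convention, an orbit takes the same flow box again if $h>0$, and the other one if $h<0$. By Lemma \ref{lem-lin}, the maps $\Psi^\pm$ converge in $C^2$ to those of $X_0$ as $X\to X_0$.

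The \emph{multipulse transitions} are defined by
\begin{equation}\label{Psi}
\Psi_0^\pm=\Psi^\pm,\qquad \Psi^\pm_{n+1}=\Psi^\pm_n\circ\Pi\circ\Psi^\pm_n ,
\end{equation}
wherever the composition makes sense. In particular, the intermediate heights must be positive. So $\Psi_n^\pm$ describes orbits that pass $2^n$ consecutive times through $\mathcal T^\pm$.

\section{The doubling operator}\label{doubling}
If we freeze $\theta$ and let the height of the transition depend only on a linear function of $w$, the return map takes the form $h\mapsto G(\re(uh^s))$. In this section we study the effect of \eqref{Psi} on $G$.

We first fix some constants. The function $7\ln(1-y)-3\ln(1-2y)$ is negative at $y=1/5$ and positive at $y=1/4$. Its derivative $(8y-1)/((1-y)(1-2y))$ is positive in between. It therefore has a simple zero $y_*\in(1/5,1/4)$, and
\begin{equation}\label{ystar}
(1-y_*)^7=(1-2y_*)^3 .
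\end{equation}
Put
$$\omega_*=\sqrt{y_*(1-2y_*)}\le 1/\sqrt8,\qquad J=\big[e^{\pi/(2\omega_*)},e^{3\pi/(2\omega_*)}\big],\qquad V=10\max J .$$
For $a>0$, let $\HH_a$ be the Hilbert space of power series $\sum c_lx^l$ with real coefficients and $\sum c_l^2a^{2l}<\infty$. Its elements are holomorphic on $|x|<a$. We write $\HH=\HH_V$. The index $j\in\{1,2\}$ is taken modulo $2$. We let $j(n)=1$ for even $n$ and $j(n)=2$ for odd $n$.

\subsection{Doubling cycles}
Given $s$, $u_j\in\CC$, $r_j>0$ and $\rho_j\in\RR$, set
$$f_j(h)=\re(u_jh^s),\qquad \mathcal R_j(G)(x)=\frac1{r_j}\,G\big(f_j(G(\rho_jx))\big).$$
Near $h=1$ we extend $f_j$ holomorphically as $(u_jh^s+\bar u_jh^{\bar s})/2$. We only use the case where $\rho_j$ is small, $|u_j|<2$, $|s|<11/10$ and $G$ is close to $1+x$. There $\mathcal R_j$ is a smooth map from an open subset of $\HH$ to $\HH$, and it depends smoothly on the parameters.

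\begin{definition}
A \emph{doubling cycle} consists of an exponent $s$ with $\omega>0$, and of $(u_j,r_j,\rho_j,G_j)$, $j=1,2$, as above, such that $u_j\neq0$ and
\begin{equation}\label{cycle}
u_jr_j^s=\rho_ju_{j+1},\qquad \mathcal R_j(G_j)=G_{j+1}.
\end{equation}
It is \emph{attracting} if $T=D\mathcal R_2(G_2)\,D\mathcal R_1(G_1)$ has spectral radius less than one.
\end{definition}

The first relation in \eqref{cycle} gives $f_j(r_jh)=\rho_jf_{j+1}(h)$. Thus $\mathcal R_j(G)\circ f_{j+1}$ is the second iterate of $G\circ f_j$, magnified by $1/r_j$.

Given a doubling cycle with exponent $s_0$, and $s$ close to $s_0$, we keep $u_1$ and $u_2$ and define
\begin{equation}\label{rs}
r_j(s)=r_j^{\omega_0/\omega},\qquad \rho_j(s)=u_j\,r_j(s)^s/u_{j+1}.
\end{equation}
The number $\rho_j(s)$ is real because $r_j(s)^{i\omega}=r_j^{i\omega_0}$. We denote the corresponding operators by $\mathcal R^s_j$.

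\begin{lemma}\label{lem-pers}
Consider an attracting doubling cycle with exponent $s_0$.
\begin{enumerate}
\item It continues to an attracting doubling cycle for every $s$ close to $s_0$.
\item For every $\delta>0$ there is $\delta'>0$ with the following property. Let $|s-s_0|\le\delta'$, and let $G^{(n)}$ be a finite or infinite sequence with $G^{(0)}=G_1$ and $\|G^{(n+1)}-\mathcal R^s_{j(n)}(G^{(n)})\|\le\delta'$. Then $\|G^{(n)}-G_{j(n)}\|\le\delta$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a suitable equivalent norm, $\mathcal R_2\circ\mathcal R_1$ is a contraction of a ball centered at $G_1$. This persists when $s$ varies, which gives (1). In (2), two consecutive steps of the sequence differ from $\mathcal R_2\circ\mathcal R_1$ by $O(\delta')$. By induction, the even terms stay within $O(\delta')$ of $G_1$, and the odd terms within $O(\delta')$ of $G_2$.
\end{proof}

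\subsection{Small scaling factors}
We look for cycles with $r_1$ and $r_2$ small. At first we ignore the first relation in \eqref{cycle}, and we use as parameters the values $r_j$ and the slopes $m_j$ of $F_j=G_j\circ f_j$ at $h=1$. Let $P=(s,m_1,m_2,r_1,r_2)$ vary in a small neighbourhood of
$$P_*=(1+i\omega_*,\,-1,\,y_*-1,\,0,\,0).$$

\begin{lemma}\label{lem-shape}
There are $G_j\in\HH$ and $u_j\in\CC$, depending smoothly on $P$, such that:
\begin{enumerate}
\item $G_j(0)=G_j'(0)=1$, $F_j(1)=r_j$ and $F_j'(1)=m_j$;
\item if $r_1,r_2>0$, then $\mathcal R_j(G_j)=G_{j+1}$, with $\rho_j=r_j/m_j$;
\item if $r_1=r_2=0$, then $G_j(x)=1+x$, $\re u_j=-1$ and $\re(su_j)=m_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_j$ be close to $1+x$, with $G_j(0)=G_j'(0)=1$. Since $\omega\ne0$, the equations
$$G_j(\re u_j)=r_j,\qquad G_j'(\re u_j)\re(su_j)=m_j$$
determine $u_j$ as a smooth function of $(G_j,P)$. At $P_*$ and $G_j=1+x$ we have $u_1=-1$ and $|u_2|^2=(1-y_*)/(1-2y_*)<3/2$. For a fixed small $\eta>0$ we can write
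$$F_j(G_j(x))=r_j+m_jx+x^2S_j(x),$$
where $S_j\in\HH_\eta$ depends smoothly on $(G_j,P)$. The equations in (2) become
$$G_{j+1}(x)=1+x+r_jm_j^{-2}x^2S_j(r_jx/m_j),\qquad j=1,2.$$
The right-hand sides are smooth also at $r_j=0$, where they equal $1+x$ for every $G_j$. The implicit function theorem gives the result.
\end{proof}

We recall a fact about trace class operators on a Hilbert space \cite[Chapter 3]{Simon}. The non-zero eigenvalues of such an operator $T$ are the inverses of the zeros of the entire function
\begin{equation}\label{fred}
\det(I-\zeta T)=1+\sum_{q\ge1}(-\zeta)^qe_q,\qquad e_q=\tr\Lambda^qT,
\end{equation}
where $\Lambda^q$ denotes the exterior power. The next lemma computes these traces in the limit of small $r_j$. The important point is that the same factor $\Delta_j$ appears in $e_2$ and in $e_3$.

\begin{lemma}\label{lem-traces}
For $r_1,r_2>0$, the operator $T=D\mathcal R_2(G_2)D\mathcal R_1(G_1)$ given by Lemma \ref{lem-shape} is of trace class, and each $e_q$ is continuous in $P$. Let
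$$\Delta_j=2m_j(1+m_j)+(2\nu-1)m_j+|s|^2 .$$
As $(r_1,r_2)\to(0,0)$, uniformly in the other parameters,
$$r_1r_2e_1\to(1+m_1)(1+m_2),\qquad r_1r_2e_2\to\frac{\Delta_1\Delta_2}{m_1m_2},\qquad e_3\to\frac{\Delta_1^2\Delta_2^2}{4(m_1m_2)^3},$$
and $\sum_{q\ge4}2^q|e_q|\to0$.
\end{lemma}

\begin{proof}
We have $D\mathcal R_j(G_j)=D_jK_j$, where
\begin{align*}
K_j:\HH\to\HH_\eta,&\qquad K_jg=g\circ f_j\circ G_j+(F_j'\circ G_j)\,g,\\
D_j:\HH_\eta\to\HH,&\qquad D_jx^l=r_j^{\,l-1}m_j^{-l}x^l .
\end{align*}
The operator $K_j$ is bounded and depends continuously on $P$, including at $r_1=r_2=0$. The operator $D_j$ is diagonal, with singular values at most $r_j^{-1}(Cr_j)^l$, $l\ge0$. So $T$ is of trace class and depends continuously on $P$ in the trace norm.

The operator $\Lambda^qD_j$ multiplies $x^{l_1}\wedge\dots\wedge x^{l_q}$ by $r_j^{\,l-q}m_j^{-l}$, where $l=l_1+\dots+l_q$. The least value of $l$ is $q(q-1)/2$. It is attained only by $1\wedge x\wedge\dots\wedge x^{q-1}$. For $q\ge4$ and small $r_j$, the trace norm of $\Lambda^qD_j$ is therefore at most
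$$r_j^{-q}(Cr_j)^{q(q-1)/2}(1-Cr_j)^{-q}\le(2C)^q(Cr_j)^{q/2}.$$
Since $\|\Lambda^qK_j\|\le\|K_j\|^q$, the last assertion follows.

For $q\le3$, the operator $r_j^{q(3-q)/2}\Lambda^qD_j$ converges in trace norm to $m_j^{-q(q-1)/2}$ times the coordinate projection onto $1\wedge\dots\wedge x^{q-1}$. Hence $(r_1r_2)^{q(3-q)/2}e_q$ converges to $(m_1m_2)^{-q(q-1)/2}$ times the product of the leading principal minors of order $q$ of $K_1$ and $K_2$. These minors are taken in the basis of monomials, at $r_1=r_2=0$.

To compute them, drop the index $j$ and put $a=f''(1)$ and $b=f'''(1)$. We have $f(1)=-1$ and $f'(1)=m$. The identity $s^2=2\nu s-|s|^2$ gives $a=(2\nu-1)m+|s|^2$. Now
$$Kg(x)=g(f(1+x))+f'(1+x)g(x),$$
so the coefficients of $1,x,x^2$ in $K(1)$, $K(x)$ and $K(x^2)$ are the columns of
$$\begin{pmatrix}1+m&-1&1\\ a&2m&-2m\\ b/2&3a/2&m^2+m-a\end{pmatrix}.$$
The first two principal minors are $1+m$ and $2m(1+m)+a=\Delta$. Adding the second column to the third turns the latter into $(0,0,\Delta/2)$. So the determinant is $\Delta^2/2$.
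\end{proof}

\subsection{An attracting cycle}
We now impose the first relation in \eqref{cycle}, together with $e_1=e_2=0$. Table \ref{roles} indicates what each unknown is used for.

\begin{table}[ht]
\begin{center}
\begin{tabular}{cl}
Unknown & Role\\ \hline
$m_1$ & close to $-1$, it cancels $e_1$\\ \hline
$\omega$ & makes $\Delta_2$ small, which cancels $e_2$ and makes $e_3$ small\\ \hline
$\phi_1,\phi_2$ & angles turned along the helix between consecutive scales\\ \hline
$t,m_2$ & match the moduli of $u_1$ and $u_2$\\ \hline\hline
\end{tabular}
\end{center}
\caption{The six unknowns in the proof of Proposition \ref{prop-cycle}.}
\label{roles}
\end{table}

\begin{proposition}\label{prop-cycle}
There is a sequence of attracting doubling cycles, with $\re s$ irrational, along which
$$s\to1+i\omega_*,\qquad r_j\to0,\qquad G_j\to1+x\ \text{ in }\HH,\qquad u_1\to-1,$$
while $|u_2|<2$ and the ratios $\rho_j/r_j$ remain bounded.
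\end{proposition}

\begin{proof}
For $p=(m_1,m_2,\omega,t,\phi_1,\phi_2)\in\RR^6$ and a large $k\in\NN$, put
$$\nu=1-\frac{t\omega}{2\pi k},\qquad r_1=\exp\Big(-\frac{4\pi k+\phi_1}{\omega}\Big),\qquad r_2=\exp\Big(-\frac{2\pi k+\phi_2}{\omega}\Big).$$
As $k\to\infty$, locally uniformly in $p$ with $\omega>0$, we have $\nu\to1$, $r_j\to0$ and
$$r_1^{s-1}\to e^{2t-i\phi_1},\qquad r_2^{s-1}\to e^{t-i\phi_2}.$$
For $(\omega,m_1,m_2)$ near $(\omega_*,-1,y_*-1)$, let $G_j$, $u_j$ and $\rho_j$ be given by Lemma \ref{lem-shape}. Consider the system of six real equations
\begin{equation}\label{system}
r_1r_2e_1=0,\qquad r_1r_2e_2=0,\qquad u_2=m_1u_1r_1^{s-1},\qquad u_1=m_2u_2r_2^{s-1}.
\end{equation}
Since $\rho_j=r_j/m_j$, the last two equations are the first relation in \eqref{cycle}. All terms in \eqref{system} are continuous in $p$. By Lemmas \ref{lem-shape} and \ref{lem-traces}, they converge uniformly as $k\to\infty$ to those of
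\begin{equation}\label{limit}
\begin{gathered}
(1+m_1)(1+m_2)=0,\qquad \frac{\Delta_1\Delta_2}{m_1m_2}=0,\\
u_2=m_1u_1e^{2t-i\phi_1},\qquad u_1=m_2u_2e^{t-i\phi_2},
\end{gathered}
\end{equation}
where now
$$\Delta_j=(1+m_j)(1+2m_j)+\omega^2,\qquad u_j=-1-i\,\frac{1+m_j}{\omega}.$$

We solve \eqref{limit} by successive elimination. Write $y=1+m_2$, which is close to $y_*$.
\begin{itemize}
\item The first equation gives $m_1=-1$. Then $u_1=-1$ and $\Delta_1=\omega^2\ne0$.
\item The second equation becomes $\Delta_2=0$, that is, $\omega^2=y(1-2y)$. Then $|u_2|^2=(1-y)/(1-2y)$.
\item The arguments of the two complex equations determine $\phi_1$ and $\phi_2$ modulo $2\pi$.
\item The modulus of the third equation gives $e^{2t}=|u_2|$.
\item The modulus of the fourth equation becomes $(1-y)|u_2|^{3/2}=1$, that is, $(1-y)^7=(1-2y)^3$.
\end{itemize}
By \eqref{ystar} there is a solution $p_*$ with $y=y_*$ and $\omega=\omega_*$. At each step, the equation used has non-zero derivative in the unknown being eliminated. So $p_*$ is a non-degenerate solution, and its local Brouwer degree is $\pm1$. It follows that for all large $k$ the system \eqref{system} has a solution $p_k$, with $p_k\to p_*$.

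These solutions are doubling cycles with $e_1=e_2=0$. As $\Delta_2=0$ at $p_*$, Lemma \ref{lem-traces} gives $e_3\to0$ and $\sum_{q\ge4}2^q|e_q|\to0$. Thus for large $k$ the function \eqref{fred} has no zero in $|\zeta|\le2$, and the cycle is attracting. Finally, by Lemma \ref{lem-pers}(1) we may make $\re s$ irrational by an arbitrarily small change of each cycle.
\end{proof}

\section{Global transitions: multipulses}\label{multipulses}
We return to the two-dimensional maps \eqref{Psi}. The two signs are treated in the same way, so we omit them. Consider one of the cycles of Proposition \ref{prop-cycle}, and call its exponent $s_0$. The exponent of $X$ is a nearby number $s$.

\begin{definition}
Let $\theta_n\in\RR$, $\lambda_n\in(0,1/2)$, $G^{(n)}\in\HH$ and $\varepsilon_n>0$, and put
$$\xi=u_{j(n)}\,e^{-i\theta_n}\lambda_n^{-s}\,w .$$
We say that $\Psi_n$ has \emph{data} $(\theta_n,\lambda_n,G^{(n)},\varepsilon_n)$ if it is defined for $|\xi|\le V/2$ and on this disc
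$$\Psi_n(w)=\Big(\theta_n+A(\xi),\ \lambda_n\big[G^{(n)}(\re\xi)+E(\xi)\big]\Big),\qquad \|A\|_{C^2}+\|E\|_{C^2}\le\varepsilon_n .$$
\end{definition}

By \eqref{Pi}, the value of $\xi$ at the point $\Pi(\theta,\lambda_nh)$ is
\begin{equation}\label{xi}
u_{j(n)}\,e^{i(\theta-\theta_n)}h^s .
\end{equation}

\begin{lemma}\label{lem-step}
If the cycle is far enough along the sequence, there are $C_1,\delta_1>0$ such that the following holds for every $n$, with $j=j(n)$. Suppose that $\Psi_n$ has data $(\theta_n,\lambda_n,G^{(n)},\varepsilon_n)$, and that $|s-s_0|$, $\|G^{(n)}-G_j\|$ and $\varepsilon_n$ are at most $\delta_1$. Then $\Psi_{n+1}$ has data $(\theta_{n+1},\lambda_{n+1},G^{(n+1)},\varepsilon_n/2)$, where
$$|\theta_{n+1}-\theta_n|+\Big|\ln\frac{\lambda_{n+1}}{r_j(s)\lambda_n}\Big|+\big\|G^{(n+1)}-\mathcal R^s_j(G^{(n)})\big\|\le C_1\varepsilon_n .$$
On the disc of $\Psi_{n+1}$, the height of $\Psi_n$ lies in $[\lambda_n/2,2\lambda_n]$.
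\end{lemma}

\begin{proof}
Write $G=G^{(n)}$, $\varepsilon=\varepsilon_n$, $r=r_j(s)$, $\rho=\rho_j(s)$ and $\widehat G=\mathcal R^s_j(G)$. In this proof, the constants implicit in $O(\cdot)$ depend neither on $n$ nor on the cycle, whereas $C_1$ and $\delta_1$ may depend on the cycle. In particular $\rho=O(r)$.

Fix a small $\eta>0$, independent of the cycle. For $|\xi|\le\eta$, the number $h=G(\re\xi)+E(\xi)$ lies in $[1/2,2]$. By \eqref{xi}, the value of $\xi$ at $\Pi(\Psi_n(w))$ is $\xi'=u_je^{iA(\xi)}h^s$, and $|\xi'|\le V/2$. So $\Psi_{n+1}$ is defined for $|\xi|\le\eta$. The function $\xi'$ differs from $u_jG(\re\xi)^s$ by $O(\varepsilon)$ in $C^2$, and $G$ is bounded in $C^3$ on $[-V/2,V/2]$. Hence
$$\Psi_{n+1}(w)=\Big(\theta_n+\widehat A(\xi),\ \lambda_n\big[G(f_j(G(\re\xi)))+\widehat E(\xi)\big]\Big),$$
where $\widehat A$ and $\widehat E$ are $O(\varepsilon)$ in $C^2$ on $|\xi|\le\eta$.

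Next we rescale. By \eqref{rs} we have $\xi=\rho\tilde\xi$, where $\tilde\xi=u_{j+1}e^{-i\theta_n}(r\lambda_n)^{-s}w$. If $r$ is small, the disc $|\tilde\xi|\le V$ is contained in $|\xi|\le\eta$. On it, the height of $\Psi_{n+1}$ divided by $r\lambda_n$ is
$$Z(\tilde\xi)=\widehat G(\re\tilde\xi)+r^{-1}\widehat E(\rho\tilde\xi).$$
The second and third derivatives of $\widehat G$ on $[-V,V]$ are $O(\rho^2/r)=O(r)$. The second derivatives of the last term are $O(r\varepsilon)$. If $\delta_1$ is small, then $\widehat G$ is close to $G_{j+1}$, so that $\widehat G'(0)$ is close to $1$. Thus the differential of $Z$ at $0$ is $\tilde\xi\mapsto\re(B\tilde\xi)$, with $B=\widehat G'(0)+O(\varepsilon)$ and $\arg B=O(\varepsilon)$.

We remove this argument by sliding along the helix. Put
$$\theta_{n+1}=\theta_n+\widehat A(0),\qquad \tau=-\frac{\arg B+\widehat A(0)}{\omega}=O(\varepsilon),\qquad \lambda_{n+1}=r\lambda_ne^\tau .$$
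The variable $\xi^+$ attached to these data satisfies $\tilde\xi=c\,\xi^+$, where
$$c=e^{i\widehat A(0)+s\tau}=1+O(\varepsilon),$$
and $Bc$ is real by the choice of $\tau$. The height of $\Psi_{n+1}$ divided by $\lambda_{n+1}$ is $e^{-\tau}Z(c\,\xi^+)$. On $|\xi^+|\le V/2$ consider the difference
$$e^{-\tau}Z(c\,\xi^+)-\widehat G(\re\xi^+).$$
Its second derivatives are $O(r\varepsilon)$, by the bounds above. Since $Bc$ is real, its Taylor polynomial of degree one at $0$ has the form $a_0+a_1\re\xi^+$, with $a_0=O(\varepsilon/r)$ and $a_1=O(\varepsilon)$.

We take $G^{(n+1)}(x)=\widehat G(x)+a_0+a_1x$. The new error $E$ has zero $1$-jet at the origin, so it is $O(r\varepsilon)$ in $C^2$. The new error $A$ is $\widehat A(\rho c\,\xi^+)-\widehat A(0)$, which is also $O(r\varepsilon)$ in $C^2$. The sum of their norms is at most $\varepsilon/2$ when $r$ is small enough.
\end{proof}

Write $\sigma_n(s)=r_{j(0)}(s)\cdots r_{j(n-1)}(s)$. This number depends on $X$ only through $s$, so it is the same for the two branches.

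\begin{proposition}\label{prop-tower}
Fix a cycle as in Lemma \ref{lem-step}. For every $\delta>0$ there is $\delta_0>0$ such that, if $|s-s_0|\le\delta_0$ and $\Psi_0$ has data $(\theta_0,\lambda_0,G_1,\delta_0)$, then:
\begin{enumerate}
\item every $\Psi_n$ has data $(\theta_n,\lambda_n,G^{(n)},\varepsilon_n)$ for which
$$\varepsilon_n,\qquad \|G^{(n)}-G_{j(n)}\|,\qquad |\theta_n-\theta_0|,\qquad \Big|\ln\frac{\lambda_n}{\lambda_0\,\sigma_n(s)}\Big|$$
are all at most $\delta$;
\item on its disc, the time of flight of $\Psi_n$ is at most $C2^n$, where $C$ depends only on the cycle, on $\lambda_0$, and on bounds for $\gamma^{-1}$ and for the time of flight of $\Psi_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}
\item We may assume $\delta\le\delta_1$. Let $\delta'$ be given by Lemma \ref{lem-pers}(2), and choose $\delta_0$ so that $(1+2C_1)\delta_0\le\min\{\delta,\delta'\}$. We apply Lemma \ref{lem-step} inductively, with $\varepsilon_n=2^{-n}\delta_0$. Lemma \ref{lem-pers}(2) keeps $G^{(n)}$ within $\delta$ of $G_{j(n)}$, so the induction continues. The corrections to $\theta_n$ and to $\ln\lambda_n$ add up to at most $2C_1\delta_0$.
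\item Let $T_n$ be the largest time of flight. The intermediate height in \eqref{Psi} is at least $\lambda_n/2$, so
$$T_{n+1}\le2T_n+\gamma^{-1}\ln(2/\lambda_n)\le2T_n+C(n+1).$$
Hence $2^{-n}T_n$ is bounded.\qedhere
\end{enumerate}
\end{proof}

\section{Dynamics near the organizing center}\label{center}

\subsection{Switching between the branches}
We will make the two branches return at opposite angles. An orbit that arrives along one flow box and leaves along the other then picks up a factor $e^{i\pi}=-1$ in \eqref{xi}. If it switches again at its next arrival, the sign of its height is reversed. This leads to the function
$$\Phi(x)=-G_1(-f_1(x)),\qquad x\in J .$$
Put $\sigma=r_1r_2$.

\begin{lemma}\label{lem-switch}
If the cycle is far enough along the sequence, there are $\kappa>0$ and $x_*$ in the interior of $J$ such that $\kappa\Phi(x_*)$ is in the interior of $J$, and
$$\Phi'(x_*)=0,\qquad \Phi(\kappa\Phi(x_*))=\kappa\sigma x_* .$$
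\end{lemma}

\begin{proof}
Along the sequence, $\Phi$ converges uniformly on $J$ to $-1-x\cos(\omega_*\ln x)$. This function equals $-1$ at the endpoints of $J$ and is larger than $2$ at $e^{\pi/\omega_*}$. So $\Phi$ attains its maximum at an interior point $x_*$, with $\Phi(x_*)>1$. The function
$$x\mapsto\Phi(x)-\sigma x_*\,x/\Phi(x_*)$$
is negative at $\min J$. It is positive at $x_*$, since $\sigma$ is small. Take a zero $x_\sharp$ in between and put $\kappa=x_\sharp/\Phi(x_*)$.
\end{proof}

We now fix a cycle far enough along the sequence for Lemmas \ref{lem-step} and \ref{lem-switch} to hold. We also require that its exponent $s_0$ be as in \textbf{(H1)}, that $G_1'>0$ on $[-3V/4,3V/4]$, and that $2\sigma\max J<\min J$. For $(\theta,x)$ near $(\pi,x_*)$ define
$$Y(\theta,x)=-\kappa\,G_1\big(\re(u_1e^{i\theta}x^{s_0})\big),\qquad W(\theta,x)=\frac{\Phi(Y(\theta,x))}{\kappa\sigma}.$$
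Since $Y(\pi,x)=\kappa\Phi(x)$, Lemma \ref{lem-switch} gives $W(\pi,x_*)=x_*$ and $\partial_xW(\pi,x_*)=0$. So there is a small compact interval $I\subset J$ around $x_*$ that $W(\pi,\cdot)$ maps into its interior. By continuity there is $b\in(0,1)$ such that the rectangle $Q=[\pi-b,\pi+b]\times I$ satisfies
\begin{equation}\label{trap}
Y(Q)\subset\operatorname{int}J,\qquad W(Q)\subset\operatorname{int}I .
\end{equation}

\subsection{The organizing center}
Let $\theta^+=0$ and $\theta^-=\pi$. Choose small numbers $\lambda^\pm>0$ with $\lambda^+=\kappa\lambda^-$. The last hypothesis on $X_0$ is the following.
\begin{enumerate}
\item[\textbf{(H3)}] For $\xi=u_1e^{-i\theta^\pm}(\lambda^\pm)^{-s_0}w$ with $|\xi|\le3V/4$,
$$\Psi^\pm(w)=\big(\theta^\pm+\eta^\pm\im\xi,\ \lambda^\pm G_1(\re\xi)\big),$$
where $\eta^\pm$ are small non-zero constants.
\end{enumerate}

\begin{lemma}\label{lem-real}
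For any small values of $|\eta^\pm|>0$ and a suitable choice of their signs, every three-dimensional manifold carries a $C^\infty$ vector field satisfying \textbf{(H1)}--\textbf{(H3)}.
\end{lemma}

\begin{proof}
The maps in \textbf{(H3)} embed two small discs of $\Sigma^{\out(\pm)}$ in disjoint small open discs of $\Sigma^\inn$, centered at $(0,0)$ and $(\pi,0)$. Start with $L_{s_0}$ on $B_5$. The forward orbits of the first two discs and the backward orbits of the last two leave $B_5$ through four disjoint discs. Join these in pairs by two disjoint flow boxes outside $B_5$. Each flow box induces an embedding of a disc, and we choose the sign of $\eta^\pm$ so that the prescribed embedding has the same orientation. Two embeddings of a closed disc in an open disc with the same orientation are isotopic. Inserting the isotopy in the flow box gives \textbf{(H3)}. Finally, extend the vector field to the manifold by a partition of unity.
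\end{proof}

\begin{theorem}\label{main-thm}
Let $M$ be a closed manifold of dimension at least three and let $20\le r\le\infty$. There are a non-empty open set $\mathcal U\subset\mathcal X^r(M)$, a continuous function $\chi:M\to\RR$ and a constant $c>0$ such that every $X\in\mathcal U$ has a wandering domain $U$ with
$$\operatorname{osc}(\chi,p)\ge c\qquad\text{for all }p\in U .$$
\end{theorem}

\begin{proof}
It is enough to find a $C^{20}$-neighbourhood of a $C^\infty$ vector field with this property. In Steps 1--4 we assume $\dim M=3$.

\medskip\noindent\textbf{Step 1: choice of $\mathcal U$.}
Let $\delta>0$ be small; it is fixed in Step 2 in terms of the cycle and of $Q$. Let $\delta_0$ be given by Proposition \ref{prop-tower}. Take $X_0$ as in Lemma \ref{lem-real}, with $\eta^\pm$ so small that its transitions have data $(\theta^\pm,\lambda^\pm,G_1,\delta_0/2)$. By Lemma \ref{lem-lin}, for all $X$ in a $C^{20}$-neighbourhood $\mathcal U$ of $X_0$ we have $|s-s_0|\le\delta_0$, and $\Psi^\pm$ has data $(\theta^\pm,\lambda^\pm,G_1,\delta_0)$.

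Proposition \ref{prop-tower} now provides data for all $\Psi_n^\pm$, with angles $\theta_n^\pm$ and scales $\lambda^\pm_n$. We write $o(1)$ for quantities that tend to zero with $\delta$, uniformly in $n$ and $X$. Since the factor $\sigma_n(s)$ is common to both signs,
\begin{equation}\label{ratios}
\theta_n^\pm=\theta^\pm+o(1),\qquad \lambda_n^+/\lambda_n^-=\kappa+o(1),\qquad \lambda^+_{n+2}/\lambda^+_n=\sigma+o(1).
\end{equation}

\medskip\noindent\textbf{Step 2: a sequence of rectangles.}
For even $n$, let
$$Q_n=\{(\theta,z)\in\Sigma^\inn:\ (\theta,z/\lambda_n^+)\in Q\}.$$
We claim that the orbit of a point of $Q_n$ passes $2^n$ times through $\mathcal T^+$, then $2^n$ times through $\mathcal T^-$, and arrives in $Q_{n+2}$.

Take the point $(\theta,\lambda^+_nx)$ with $(\theta,x)\in Q$. By \eqref{xi}, it reaches $\Sigma^{\out(+)}$ at $\xi=u_1e^{i\theta}x^{s_0}+o(1)$. This lies in the disc of $\Psi_n^+$, because $x\in J$. The image under $\Psi^+_n$ has angle $o(1)$ and
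$$z=\lambda_n^+\big[G_1(\re(u_1e^{i\theta}x^{s_0}))+o(1)\big]=-\lambda_n^-x',\qquad x'=Y(\theta,x)+o(1).$$
By \eqref{trap} we have $x'\in J$ for small $\delta$. In particular $z<0$, and the orbit reaches $\Sigma^{\out(-)}$. As $\theta_n^-=\pi+o(1)$, it does so at $\xi=-u_1(x')^{s_0}+o(1)$, which lies in the disc of $\Psi_n^-$. The image under $\Psi_n^-$ has angle $\pi+o(1)$ and height $\lambda_n^-[-\Phi(x')+o(1)]$. For this map the height is $-z$. Using \eqref{ratios}, we get
$$\frac z{\lambda^+_{n+2}}=\frac{\Phi(x')}{\kappa\sigma}+o(1)=W(\theta,x)+o(1).$$
By \eqref{trap}, the image belongs to $Q_{n+2}$ if $\delta$ is small. We fix such a $\delta$, and the claim is proved.

\medskip\noindent\textbf{Step 3: the wandering domain.}
Let $U=\bigcup_{0<t<t_0}\varphi_t(\operatorname{int}Q_0)$ for a small $t_0>0$. This set is open. To see that it is wandering, it suffices to check that an orbit starting in $Q_0$ never returns to $Q_0$. Its arrivals in $\Sigma^\inn$ through $\mathcal T^+$ have angle close to $0$. Its arrivals through $\mathcal T^-$ have $z<0$, except for the last one of each series. That one lies in some $Q_n$ with $n\ge2$, and $Q_n$ is below $Q_0$ because $2\sigma\max J<\min J$.

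\medskip\noindent\textbf{Step 4: time averages.}
Choose a continuous function $\chi$ that vanishes on $B_5$ and whose integral along each passage of $X_0$ through $\mathcal T^\pm$ equals $\pm1$. After shrinking $\mathcal U$, the corresponding integrals for $X$ are within $1/10$ of $\pm1$.

Consider an orbit starting in $Q_0$. For $l=0,1,2,\dots$ it passes $4^l$ times through $\mathcal T^+$, ending at a time $t_l$, and then $4^l$ times through $\mathcal T^-$, ending at a time $t_l'>t_l$. Besides the flights of $\Psi^\pm_{2l}$, this stage contains two passages near $O$, of duration $O(l+1)$. So Proposition \ref{prop-tower}(2) gives $t_l\le C4^l$, with $C$ uniform in $\mathcal U$. Let $S_l=1+4+\dots+4^l<4^{l+1}/3$. The integrals of $\chi$ along the orbit satisfy
$$\int_0^{t_l}\chi\,dt\ge\frac9{10}S_l-\frac{11}{10}S_{l-1}\ge\frac8{10}\,4^l,\qquad \int_0^{t_l'}\chi\,dt\le\frac2{10}S_l\le\frac3{10}\,4^l .$$
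Therefore
$$\frac1{t_l}\int_0^{t_l}\chi\,dt-\frac1{t_l'}\int_0^{t_l'}\chi\,dt\ge\frac{4^l}{2t_l}\ge\frac1{2C}.$$
Since $t_l\to\infty$, this gives $\operatorname{osc}(\chi,p)\ge c=1/(2C)$ on $Q_0$, and hence on $U$.

\medskip\noindent\textbf{Step 5: higher dimensions.}
Let $d=\dim M\ge4$, and let $X_0$ and $\chi$ be as above on the sphere $S^3$. Embed $S^3\times\RR^{d-3}$ in $M$. Near $S^3\times\{0\}$, take the vector field $(X_0(p),-Kv)$ and the function $(p,v)\mapsto\chi(p)$, and extend both to $M$. For large $K$ the sphere is $20$-normally attracting.

We use the persistence theorem of Hirsch, Pugh and Shub \cite[Theorem 4.1]{HPS}. Every $C^{20}$-close vector field $X$ has an invariant sphere $S$, which is the graph of a $C^{20}$-small function on $S^3$. Moreover, the strong stable leaves define a continuous retraction $\pi_S$ from a neighbourhood of $S$ onto $S$. It commutes with the forward flow, and the distance between $\varphi_t(p)$ and $\varphi_t(\pi_S(p))$ tends to zero.

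The projection of $X|_S$ to $S^3$ is $C^{20}$-close to $X_0$, so Steps 1--4 give a wandering domain $U\subset S$. Then $\pi_S^{-1}(U)$ is a wandering domain in $M$, and $\operatorname{osc}(\chi,p)=\operatorname{osc}(\chi,\pi_S(p))\ge c$ on it.
\end{proof}

Recall that the \emph{basin} of an invariant probability measure is the set of points whose time averages converge to it. The measure is \emph{physical} if its basin has positive Lebesgue measure.

\begin{corollary}\label{cor}
The following statements hold.
\begin{enumerate}
\item Let $M$ and $r$ be as in Theorem \ref{main-thm}. The vector fields for which the basins of the physical measures cover almost all of $M$ are not dense in $\mathcal X^r(M)$.
\item For some $D\in\NN$, the space of polynomial vector fields on $\RR^3$ of degree at most $D$ contains a non-empty open set all of whose elements have an open set of points with bounded forward orbit and historic behaviour.
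\end{enumerate}
\end{corollary}

\begin{proof}
A point with historic behaviour belongs to no basin, which gives (1). For (2), carry out the construction in $\RR^3$. Steps 1--4 only require $X$ to be $C^{20}$-close to $X_0$ on a compact set. By the Weierstrass theorem some polynomial vector field is that close, and then so are all nearby ones of the same degree.
\end{proof}

\begin{remark}
On a closed orientable surface, Morse--Smale vector fields are dense by Peixoto's theorem \cite{Peixoto}, and all their time averages converge. So Theorem \ref{main-thm} does not extend to dimension two.
\end{remark}

\section{Concluding Remarks}\label{conclusion}
We have shown that historic behaviour on a set of positive measure can be an open property of flows. Any smooth family of vector fields contained in $\mathcal U$ displays it for every value of the parameter. So convergence of time averages almost everywhere is not dense, and it does not hold for almost every parameter in generic families either.

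Two facts make this possible. The first is that the doubling operator has an attracting cycle, which removes the need for infinitely many adjustments of the vector field. The second is that the scaling factors of this cycle depend only on the eigenvalues at $O$. The two branches of $W^u(O)$ therefore remain synchronized, although a perturbation acts on them independently.

Several questions are not answered here. The argument relies on an equilibrium, and it says nothing about open sets of diffeomorphisms or of non-singular flows. The bound $r\ge20$ comes from Lemma \ref{lem-lin}, since the rest of the three-dimensional proof only uses $C^2$ transition maps, and we have not tried to lower it. The set $\mathcal U$ and the domain $U$ are very small, and we have no estimate for the degree $D$ in Corollary \ref{cor}. It would be interesting to know whether there is an open set of systems in which almost every point of a trapping region has historic behaviour.

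\end{document}
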